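\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent\textit{Proof}: }
\newcommand{\eop}{\hfill$\square$\medskip}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}

\begin{document}
\title{\textbf{Spontaneous Magnetization up to the Weiss Temperature in a Short-Range Quantum Heisenberg Ferromagnet}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the isotropic spin-$\frac12$ quantum Heisenberg ferromagnet on $\mathbb Z^d$, $d\ge4$, with an exponentially decaying coupling of range $R$. We prove that at \textit{every} temperature below the Weiss temperature it is spontaneously magnetized once $R$ is large but \textit{fixed}, and that the spontaneous magnetization converges to the Weiss curve as $R\to\infty$. The approximating Hamiltonian method shows that small blocks carry the mean-field moment. Their alignment follows from a bound of infrared type on the response to sources, which is uniform in the magnetic field. Reflection positivity, which fails for this model, is not used.
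\end{abstract}

\section{Introduction}

Weiss theory predicts that a spin-$\frac12$ ferromagnet whose couplings at each site add up to one orders at $\beta=1$, with magnetization solving $m=\tanh\beta m$. For the quantum Heisenberg model with \textit{infinite-range} coupling this is a theorem, see \cite{T}, \cite{P}. For couplings of large finite range $R$, free energies converge to their mean-field values as $R\to\infty$ \cite{LP}, \cite{L}, \cite{BPR}. But this is true in one dimension too, so it says nothing about order at finite $R$.

The question is whether the limits of zero field and infinite range can be \textit{interchanged}. For Ising spins they can \cite{CP}, \cite{BZ}. For classical vector spins with reflection-positive couplings one has infrared bounds \cite{FSS}, \cite{BCC}. For the quantum ferromagnet the infrared bound discussed in \cite{DLS} remains, as far as we know, unproved, and reflection positivity fails \cite{S}. Here we answer the question affirmatively for this model in dimensions $d\ge4$.

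For the mean-field step we use the method that Dorlas, Pastur and Zagrebnov \cite{DPZ} applied to bosons with infinite-range hopping, following \cite{BT} and \cite{PS}. One replaces a collective operator by a number. The error is a variance, the variance is controlled by second derivatives of the pressure with respect to \textit{sources}, and these are small after smoothing over the sources. Applied to blocks, this shows that each block carries the Weiss moment.

To align the blocks we bound the same second derivatives, but now uniformly as the field tends to zero. For this we average over the \textit{positions} of the sources. An exact change of variables carries a source away along a random path. Two paths cost something only where they meet. This cost is summable when the linearized self-consistency equation of the approximating Hamiltonian is supercritical, that is, for $\beta>1$.

Several ingredients come from elsewhere. Paths with few intersections are due to \cite{BPP}, and our multiscale construction is a variant of \cite{HM}. They were used for synchronization and symmetry breaking in \cite{AS}, \cite{GS}. Averaging changes of world lines over such paths before taking a second moment is the mechanism of the recent work \cite{O2} on hard spheres. Our elementary moves resemble those of the worm algorithm \cite{PST}. We also use Lee--Yang theory \cite{A}, \cite{SF}, \cite{N}, \cite{LS}, and a continuity argument of the kind used in \cite{BFS}.

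Section 2 contains the model and the results. Section 3 treats the limiting mean-field Hamiltonian and reduces the main theorem to a fluctuation bound. That bound is proved in Section 4. Section 5 lists what is left open.

\section{Model and Main Theorem}

Let $j$ be a continuous function on $[0,\infty)$ such that $e^rj(r)$ is bounded above and below by positive constants and $\int_{\mathbb R^d}j(|z|)\,dz=1$. For an integer $R\ge1$ put $\ell:=\lfloor\sqrt R\rfloor$. Let $\Lambda$ be the torus $(\mathbb Z/L\mathbb Z)^d$ of volume $V$, where $L\ge R^2$ is a multiple of $\ell R$, and let $|x-y|$ be the distance on it. With Pauli matrices $\sigma_x=(\sigma^1_x,\sigma^2_x,\sigma^3_x)$ we define
\begin{equation}\label{H}
H:=-\frac12\sum_{x,y}J_{xy}\,\sigma_x\cdot\sigma_y-h\sum_x\sigma^1_x,\qquad
J_{xy}:=\frac{j(|x-y|/R)}{\sum_{u\in\Lambda}j(|u|/R)} .
\end{equation}
Thus $\sum_yJ_{xy}=1$. Write $Z=\Tr e^{-\beta H}$, let $\langle\,\cdot\,\rangle$ be the Gibbs state, and let
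\[
(A,B):=Z^{-1}\int_0^1\Tr\big(e^{-(1-t)\beta H}Ae^{-t\beta H}B\big)\,dt
\]
be the Duhamel two-point function. The pressure $(\beta V)^{-1}\ln Z$ has a limit $p_R(h)$ as $L\to\infty$. The \textit{spontaneous magnetization} $m_R(\beta)$ is the right derivative of $p_R$ at $h=0$. By $m_W(\beta)$ we denote the largest solution of $m=\tanh\beta m$.

\begin{remark}\rm
The closest results known to us concern low temperatures and nearest-neighbour coupling. Spin-wave asymptotics of the free energy were proved in \cite{CGS}. Spontaneous magnetization for $d\ge3$ at sufficiently low temperature has been announced in \cite{O1}. We cite that announcement from memory and use nothing from it. We know of no earlier result that gives order up to an asymptotically sharp mean-field temperature, or the limiting magnetization curve.
\end{remark}

\begin{theorem}\label{main}
Let $d\ge4$. For every $\beta>0$,
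\[
\lim_{R\to\infty}m_R(\beta)=m_W(\beta).
\]
In particular, for every $\beta>1$ one has $m_R(\beta)>0$ for all sufficiently large $R$.
\end{theorem}

For $f:\Lambda\to\mathbb R$ put $\sigma^a(f):=\sum_xf_x\sigma^a_x$. Let $x^{(1)}$ be the first coordinate of $x$. Cut $\Lambda$ into \textit{slabs} $\Pi_i:=\{x:iR\le x^{(1)}<(i+1)R\}$ and set
\begin{equation}\label{norm}
\|f\|_*^2:=\sum_xf_x^2+R^{-d}\sum_i\Big(\sum_{x\in\Pi_i}f_x\Big)^2 .
\end{equation}
The following bound takes the place of an infrared bound.

\begin{theorem}\label{fluct}
Let $d\ge4$ and $\beta>1$. There are $K$ and $R_0$ such that, for $R\ge R_0$, $0<h\le1$, $L\ge L_0(R,h)$ and all $f\ge0$,
\[
\sum_{a=1}^3\big(\langle\sigma^a(f)^2\rangle-\langle\sigma^a(f)\rangle^2\big)\le K\|f\|_*^2 .
\]
\end{theorem}

Below, $c$ and $C$ are positive constants depending only on $d$, $j$ and $\beta$. The symbol $o(1)$ refers to $R\to\infty$, uniformly in $L$ and in $0\le h\le1$. We use the inequality of Harris \cite{Ha}: for self-adjoint $A$ and any Hamiltonian,
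\begin{equation}\label{harris}
\langle A^2\rangle\le(A,A)+\tfrac{\beta}{12}\langle[A,[H,A]]\rangle .
\end{equation}
It follows from $u\coth u\le1+u^2/3$ in an eigenbasis of $H$. For \eqref{H} and $A=\sigma^a(f)$, the double commutator has norm at most $C\sum_xf_x^2$.

\section{Limiting Hamiltonian}

\subsection{Infinite-range coupling}

For a block $B$ of $n$ spins put $\mathbf s_B:=n^{-1}\sum_{x\in B}\sigma_x$. For $0\le g\le1$ and a source $\nu\in\mathbb R^3$, let $p_B(g,\nu)$ be the pressure of
\[
H_B:=-n\big(\tfrac g2\,\mathbf s_B^2+\nu\cdot\mathbf s_B\big).
\]
The \textit{approximating Hamiltonian} is $H_B(z):=H_B+\frac{ng}2(\mathbf s_B-z)^2$, $z\in\mathbb R^3$. It describes independent spins, and the supremum of its pressure over $z$ is
\[
P(g,|\nu|):=\sup_z\big\{-\tfrac g2z^2+\beta^{-1}\ln2\cosh\beta|gz+\nu|\big\}.
\]
The right derivative of $P(1,\cdot)$ at $0$ is $m_W$. The left derivative of $P(\cdot,0)$ at $1$ is $m_W^2/2$.

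\begin{lemma}\label{ahm}
For $|\nu|\le1$ one has $p_B(g,\nu)\le P(g,|\nu|)+Cn^{-1/2}$.
\end{lemma}

\pf We follow \cite{DPZ}. Apply the Bogoliubov convexity inequality with $z=\langle\mathbf s_B\rangle_{H_B}$, and then \eqref{harris}. Since $\mathbf s_B^2$ commutes with $\mathbf s_B$, for $|\nu|\le2$ this gives
\[
p_B-P\le\frac g2\big\langle(\mathbf s_B-z)^2\big\rangle_{H_B}\le\frac Cn\,(\Delta_\nu p_B+1).
\]
Both $p_B$ and $P$ are $1$-Lipschitz in $\nu$. By the divergence theorem, the mean of $\Delta_\nu p_B$ over a ball of radius $n^{-1/2}$ is at most $3n^{1/2}$. Averaging over the ball centred at the given $\nu$ proves the lemma. \eop

\subsection{Large finite range}

Divide $\Lambda$ into cubes $B$ of side $\ell$. Let $p_\Lambda(g,h)$ be the pressure of \eqref{H} with $J$ replaced by $gJ$.

\begin{lemma}\label{kac}
Uniformly in $0\le g\le1$,
\[
P(g,h)\le p_\Lambda(g,h)\le P(g,h)+o(1),\qquad
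2\,\partial_gp_\Lambda(1,h)\le\langle\mathbf s_B^2\rangle+o(1).
\]
\end{lemma}

\pf The lower bound is the variational principle with a product state. Next replace $J_{xy}$ by its average over the pair of cubes containing $x$ and $y$. As $\ell/R\to0$, this changes $\sum J_{xy}\sigma_x\cdot\sigma_y$ by $o(1)V$ in norm. The averaged matrix is symmetric and stochastic, and $2\,\mathbf s_B\cdot\mathbf s_{B'}\le\mathbf s_B^2+\mathbf s_{B'}^2$. Hence
\[
\sum_{x,y}J_{xy}\,\sigma_x\cdot\sigma_y\le\ell^d\sum_B\mathbf s_B^2+o(1)V .
\]
Lemma \ref{ahm} now gives the upper bound on the pressure. Taking expectations and using translation invariance gives the last assertion. \eop

\noindent\textit{Proof of Theorem \ref{main}, given Theorem \ref{fluct}}: By convexity, $m_R\le(p_R(h)-p_R(0))/h$. Letting $R\to\infty$ and then $h\downarrow0$, Lemma \ref{kac} yields $\limsup_Rm_R\le m_W$. This settles the case $\beta\le1$.

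Let $\beta>1$ and $m_\Lambda(h):=\langle\sigma^1_x\rangle\ge0$. The other two components have zero mean. For $f=\ell^{-d}1_B$ we have $\|f\|_*^2\le\ell^{-d}+R^{-d}$. Theorem \ref{fluct}, Lemma \ref{kac} and convexity in $g$ give, for $0<\lambda<1$ and $L\ge L_0(R,h)$,
\[
m_\Lambda(h)^2\ge\langle\mathbf s_B^2\rangle-o(1)\ge\frac2\lambda\big(P(1,h)-P(1-\lambda,h)-o(1)\big).
\]
Also $\limsup_Lm_\Lambda(h)\le(p_R(2h)-p_R(h))/h$, and the right side tends to $m_R$ as $h\downarrow0$. Take $L\to\infty$, $h\downarrow0$, $R\to\infty$, $\lambda\downarrow0$, in this order. The result is $\liminf_Rm_R^2\ge m_W^2$. \eop

\section{Fluctuations}

From now on $\beta>1$ and $0<h\le1$. We write $b_x^*=(\sigma^1_x+i\sigma^2_x)/2$ and $b_x=(\sigma^1_x-i\sigma^2_x)/2$, and define $b^*(f)$, $b(f)$ by linearity. Rotations about the first axis leave $H$ invariant. Therefore
\begin{equation}\label{chi}
\chi(f):=(\sigma^3(f),\sigma^3(f))=(\sigma^2(f),\sigma^2(f))=2(b^*(f),b(f))-2(b^*(f),b^*(f)).
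\end{equation}
The first equality is the only place where we need the full rotation symmetry beyond Lee--Yang theory. It allows a bound on $\sigma^2$ to be fed back as information on $\sigma^3$.

\subsection{Zeros in the source variables}

\begin{lemma}\label{LY}
Let $f\ge0$. Then:
\begin{itemize}
\item[(a)] $\langle e^{\sigma^3(t)}\rangle\le\exp\big(\frac12\langle\sigma^3(f)^2\rangle\big)$ whenever $|t_x|\le f_x$ for all $x$;
\item[(b)] $(\sigma^1(f),\sigma^1(f))-\langle\sigma^1(f)\rangle^2\le\chi(f)$;
\item[(c)] $\chi(f)\le(\beta h)^{-1}\sum_xf_x^2$.
\end{itemize}
\end{lemma}

\pf Call a polynomial \textit{stable} if it does not vanish when all its variables have positive real part. We use two facts. If $Q$ is stable, then $(1+\partial_z\partial_w)Q$ is stable or zero \cite[Proposition 2.2]{LS}. By Hurwitz's theorem, the same holds after setting a variable equal to $0$.

To an operator $A$ attach the symbol $\sum A_{\eta\eta'}z^\eta w^{\eta'}$, where $\eta,\eta'\in\{0,1\}^\Lambda$ label the eigenbasis of the $\sigma^3_x$. Products and traces are formed by the two operations just named. The identity on one site has symbol $1+zw$. The operators $1+ub^*_x$ and $1+vb_x$ have symbols $1+z(w+u)$ and $1+w(z+v)$. For real $t$, the operator $e^{t\sigma^3_x}$ has symbol $e^{-t}+e^tzw$. All these are stable, with $u,v$ counted as variables.

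For $t\ge0$ the symbol of $e^{t\sigma_1\cdot\sigma_2}$ is a positive multiple of
\[
(1+z_1w_1)(1+z_2w_2)+\tanh(2t)\,(1+z_1w_2)(1+z_2w_1).
\]
At a zero, the cross ratio of $z_1,z_2,-1/w_1,-1/w_2$ would be negative. The four points would then lie on a circle or line, with the first two separating the last two. This is impossible, because the two pairs lie in opposite half-planes.

Let $H_0$ be \eqref{H} with $h=0$. The Trotter formula and Hurwitz's theorem show that
\begin{align*}
\Xi(u,v)&:=\Tr e^{-\beta H_0+b^*(u)+b(v)}\ne0&&\text{if all }\operatorname{Re}u_x,\operatorname{Re}v_x>0,\\
\Theta(s)&:=\Tr\big(e^{-\beta H_0+\beta h\sum_x\sigma^3_x}\,e^{s\sigma^1(f)}\big)\ne0&&\text{if }\operatorname{Re}s>0 .
\end{align*}

(a) After a rotation, $\Theta(s)=Z\langle e^{s\sigma^3(f)}\rangle$. This function is even, of exponential type, and has only imaginary zeros. Its Hadamard product gives (a) for $t=f$, as in \cite{N}. In a suitable eigenbasis of the $\sigma^1_x$, both $e^{-\tau H}$ and $\sigma^3_x$ have non-negative entries. Hence all expectations of products of the $\sigma_x^3$ are non-negative, and $\langle e^{\sigma^3(t)}\rangle\le\langle e^{\sigma^3(f)}\rangle$.

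(b) Rotation about the third axis gives $\Xi(u,v)=\Xi(e^{-i\alpha}u,e^{i\alpha}v)$. Take $u=\beta h+sf$ with $\operatorname{Im}s>0$, and $v=\beta h$. For $\alpha<\pi/2$ close to $\pi/2$, all rotated variables have positive real part. So the real entire function $s\mapsto\Xi(\beta h+sf,\beta h)$ has only real zeros. It is of exponential type, so its logarithm has a non-positive second derivative at $0$. This says $(b^*(f),b^*(f))\le\langle b^*(f)\rangle^2$, which is (b).

(c) The entries $(\sigma^3_x,\sigma^3_y)$ are non-negative, for the reason given in (a). Rotating the field shows that their row sums equal $m_\Lambda(h)/(\beta h)$. \eop

\subsection{Random paths}

Fix $\epsilon>0$ with $\theta:=e^{3\epsilon}/\beta<1$. Let $\mathcal B\subset\mathbb R^d$ be a closed ball about $0$. Choose it so large that the operator with kernel $j(|u-v|)$ on $L^2(\mathcal B)$ has top eigenvalue at least $e^{-\epsilon/3}$. The eigenfunction $\varphi$ is continuous and strictly positive on $\mathcal B$. Normalize it by $\max\varphi=1$ and extend it by zero.

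Let $U_{p,i}$ be independent and uniform in the cube $[-1,1]^3$ of the coordinates $2,3,4$. Put
\[
\xi(k):=\sum_{p\ge0}\sum_{i\ge1}2^{3p/4}\,U_{p,i}\,\big(1-|2^{-p}k-i|\big)_+ .
\]
Then $\xi(0)=0$, and the increments of $\xi$ are bounded by an absolute constant. The \textit{skeleton} from $x$ is
\[
z_k:=x+\eta R\,(ke_1+\xi(k)),\qquad0\le k\le N,
\]
where $\eta>0$ is a small constant. We always take $L$ large in terms of $R$ and $N$.

Put $\varphi_k(y):=\varphi((y-z_k)/R)$. Given the skeleton, the \textit{path} $\gamma=(x_0,\dots,x_N)$ starts at $x_0=x$. Its next site $x_{k+1}=y$ is chosen among the unvisited sites with probability proportional to $J_{x_ky}\varphi_{k+1}(y)$. Thus steps have length at most $CR$, and each slab contains at most $C$ sites of $\gamma$.

Choose $\eta$ so small that a shift by $(z_{k+1}-z_k)/R$ changes $j(|u-v|)$, $u,v\in\mathcal B$, by a factor of at most $e^{\epsilon/3}$. Riemann sums converge uniformly, and the visited sites carry weight $O(R^{-d})$. So for large $R$ the normalizing sum is at least $e^{-\epsilon}\varphi_k(x_k)$, and
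\begin{equation}\label{trans}
\mathbf P(x_{k+1}=y\mid\text{skeleton},x_0,\dots,x_k)\le e^{\epsilon}J_{x_ky}\frac{\varphi_{k+1}(y)}{\varphi_k(x_k)}\le CR^{-d}.
\end{equation}

A \textit{common step} of two paths is an ordered pair $(x_{k-1},x_k)=(x'_{l-1},x'_l)$. A \textit{run} is a maximal common subpath, possibly a single site. Put $\rho(x):=R^{-d}e^{-|x|/2R}$. For a constant $D\ge2$ define
\begin{equation}\label{W}
\W(\gamma,\gamma'):=\exp\Big(D\sum_{k,l}\rho(x_k-x'_l)\Big)\,D^{\#\text{runs}}\prod_{\text{common steps }(u,v)}\frac{e^{2\epsilon}}{\beta J_{uv}} .
\end{equation}
For large $R$ all factors are at least one, and truncating the paths does not increase $\W$.

\begin{lemma}\label{paths}
Fix $D$. For large $R$ and independent paths from $x$ and $y$,
\[
\Gamma_{xy}:=\mathbf E(\W-1)\le C\delta_{xy}+CR^{-d}\big(1+|x^{(1)}-y^{(1)}|/R\big)^{-5/4},
\]
where $C$ may depend on $D$ but not on $N$.
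\end{lemma}

\pf Put $\M_l:=\sum_ke^{-|z_k-z'_l|/2R}$ and $\M:=\sum_l\M_l$. The first factor in \eqref{W} is at most $e^{CR^{-d}\M}$. The rest equals $\prod_lF_l$. Here $F_l=1$ if $x'_l\notin\gamma$, $F_l=e^{2\epsilon}/(\beta J_{x'_{l-1}x'_l})$ if $x'_l$ is entered by a common step, and $F_l=D$ otherwise.

Fix both skeletons and $\gamma$, and let $\varphi'_l$ belong to the second skeleton. Put $v_l=1$ if $x'_l\notin\gamma$, and $v_l=[(1-\theta)\varphi'_l(x'_l)]^{-1}$ otherwise. At most one choice of $x'_{l+1}$ makes a common step, and at most $C\M_{l+1}$ possible choices lie on $\gamma$. By \eqref{trans},
\begin{align*}
\mathbf E(F_{l+1}v_{l+1}\mid x'_0,\dots,x'_l)&\le1+\theta v_l1_{\{x'_l\in\gamma\}}+CR^{-d}\M_{l+1}\\
&\le v_l\,(1+CR^{-d}\M_{l+1}).
\end{align*}
Moreover $v_N\ge1$ and $F_0v_0\le1+C1_{\{y\in\gamma\}}$. Given the skeletons, the event $y\in\gamma$ has probability at most $\delta_{xy}+CR^{-d}\M_0$. Hence
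\begin{equation}\label{micro}
\mathbf E(\W\mid\text{skeletons})\le(1+C\delta_{xy})\,e^{CR^{-d}\M}.
\end{equation}

It remains to average over the skeletons. If $|x-y|\ge L/4$, then $\M\le(1+L/R)^{-5/4}$ for large $L$. Otherwise we may work in $\mathbb R^d$. Since $\M$ is symmetric in the skeletons, assume $r:=(y^{(1)}-x^{(1)})/R\ge0$ and fix the second skeleton. Then $\M=\sum_kX_k$, where
\[
X_k\le\sum_{l\ge0}e^{-|\eta(k-l)-r|/4}\,e^{-\eta|\xi(k)-\zeta_l|/4}\le C
\]
with fixed points $\zeta_l\in\mathbb R^3$.

Let $\mathcal F_u$ be generated by those $U_{p,i}$ whose coefficient in $\xi$ does not vanish identically on $[0,u]$. Then $X_u$ is $\mathcal F_u$-measurable. If $k-u\ge3$, choose $p$ with $2^p\le(k-u)/3<2^{p+1}$, and let $i$ be the integer nearest to $2^{-p}k$. The variable $U_{p,i}$ is independent of $\mathcal F_u$, and its coefficient in $\xi(k)$ is at least $\frac122^{3p/4}$. Integrating over it gives
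\[
\mathbf E(X_k\mid\mathcal F_u)\le C(1+k-u)^{-9/4}\,e^{-(r-\eta k)_+/4},\qquad k\ge u .
\]
For $k-u<3$ this bound is trivial. Consequently
\[
\sum_k\mathbf EX_k\le C(1+r)^{-5/4},\qquad\sum_{k>u}\mathbf E(X_k\mid\mathcal F_u)\le C .
\]
For small $t$ we have $e^{t\M}\le\prod_k(1+2tX_k)$. Expand the product and condition successively. This gives $\mathbf Ee^{t\M}-1\le Ct(1+r)^{-5/4}$. Now take $t=CR^{-d}$ and use \eqref{micro}. \eop

\subsection{World lines and transport of a source}

Up to an additive constant,
\[
-H=\sum_{x,y}2J_{xy}\,b_xb^*_y+h\sum_x(b_x+b^*_x)+\mathcal U(\sigma^3),
\]
where the first sum includes $x=y$, and
\[
\mathcal U(s):=\frac12\sum_{x,y}J_{xy}s_xs_y+J_{00}\sum_xs_x .
\]
Add a ghost site $\dagger$. Define rates $\kappa_{xy}=2J_{xy}$, $\kappa_{x\dagger}=\kappa_{\dagger x}=h$ and $\kappa_{\dagger\dagger}=V$. The last rate only changes the normalization.

An \textit{event} $(x,y,\tau)$, with $\tau$ on the circle of length $\beta$, is a down-flip at $x$ together with an up-flip at $y$. Nothing is flipped at $\dagger$. If $x=y$, the up-flip comes first. A \textit{configuration} $\omega$ consists of finitely many events and of periodic trajectories $s_x(\tau)=\pm1$ having exactly these flips. Its weight is
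\[
w(\omega):=\text{const}\cdot\prod_{\text{events}}\kappa_{xy}\;\exp\int_0^\beta\mathcal U(s(\tau))\,d\tau ,
\]
with respect to Lebesgue measure on the event times and counting measure on the rest. By the Dyson expansion we may choose the constant so that the total mass is $Z$. Let $\mathsf E$ denote the normalized expectation.

We also consider configurations with prescribed \textit{free} flips, which belong to no event and carry no rate. Their total mass is a trace with operators $b_x$, $b^*_x$ inserted. By H\"older's inequality for traces it is at most $Z$. More generally, let $\phi_x:=\sum_yJ_{xy}\sigma^3_y$ and $I\subset\Lambda$. If $\mathcal U$ is replaced by $\mathcal U+2\sum_{x\in I}|\phi_x|$, the mass is at most
\begin{equation}\label{ZI}
Z_I:=\Tr\exp\Big(-\beta H+2\beta\sum_{x\in I}|\phi_x|\Big),
\end{equation}
whatever the number of free flips.

Let $\gamma=(x_0,\dots,x_n)$, $n\ge1$, be an initial part of a path. Start from a configuration $\omega_1$ with one free up-flip at $(y_1,\tau_1)$, where $y_1=x_0$ and $\tau_1$ is uniform. We call this flip the \textit{loose end}. For $k=1,\dots,n$, add the event $a_k=(x_k,y_k,\tau_k)$, which absorbs the loose end $(y_k,\tau_k)$. Then repair the trajectory of $x_k$ in one of two ways.
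\begin{itemize}
\item[(I)] If $x_k$ had no flips, give it an up-flip at a fresh uniform time $\tau_{k+1}$, and put $y_{k+1}=x_k$.
\item[(II)] Otherwise the up-flips of $x_k$ cut the circle into arcs, closed on the left, each containing one down-flip. The old down-flip in the arc of $\tau_k$ belongs to an event $(x_k,y_{k+1},\tau_{k+1})$. Delete that event.
\end{itemize}
In both cases the new loose end is $(y_{k+1},\tau_{k+1})$. If $y_{k+1}=\dagger$, it is just a time. Finally add $a_{n+1}=(\dagger,y_{n+1},\tau_{n+1})$.

This procedure never fails, and it produces a configuration $\omega$ without free flips. Step $k$ changes only the trajectory of $x_k$ and the events with first entry $x_k$. We call these data the \textit{row} of $x_k$.

A \textit{history} of $\omega$ lists the events $a_k$, the types of the steps, and the initial signs of the sites used in steps of type I. It determines $\omega_1$. The event times of $\omega$ are exactly those of $\omega_1$, together with $\tau_1$ and the fresh times. So the image measure has density
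\begin{equation}\label{Y}
Y_\gamma(\omega)=\sum_{\text{histories}}\beta^{-1-n_{\rm I}}\,\frac{w(\omega_1)}{w(\omega)},
\end{equation}
where $n_{\rm I}$ is the number of steps of type I. Time reversal sends $(x,y,\tau)$ to $(y,x,-\tau)$ and preserves $w$. Let $\bar Y_\gamma$ be $Y_\gamma$ composed with it. This variable arises in the same way from a free \textit{down}-flip at $x_0$.

\subsection{Second moments}

The next lemma assumes that
\begin{equation}\label{hyp}
Z_I\le e^{\epsilon|I|}Z\quad\text{for every subset $I$ of a path}.
\end{equation}
We shall verify this in Section 4.5.

\begin{lemma}\label{second}
There is $D$, depending only on $d,j,\beta$, such that for large $R$ condition \eqref{hyp} implies the following. For $\gamma=(x_0,\dots,x_n)$ and $\gamma'=(x'_0,\dots,x'_{n'})$,
\begin{align}
\mathsf E\,Y_\gamma\bar Y_{\gamma'}&\ge(b^*_{x_0},b_{x'_0})-(\W-1),\label{low}\\
\mathsf E\,Y_\gamma Y_{\gamma'}&\le(b^*_{x_0},b^*_{x'_0})+(\W-1)+C\,\W\,G,\label{up}
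\end{align}
where $G:=h^{-1}\big(\delta_{x_nx'_{n'}}+\rho(x_n-x'_{n'})\big)+V^{-1}$.
\end{lemma}

\pf Put $S:=\sum_{k,l}J_{x_kx'_l}\le C\sum_{k,l}\rho(x_k-x'_l)$. By \eqref{Y}, each left side multiplied by $Z$ is an integral over $\omega$ and two histories. If these have initial configurations $\omega_1$ and $\omega_2$, the integrand is
\begin{equation}\label{triple}
\beta^{-2-n_{\rm I}-n'_{\rm I}}\;w(\omega_1)\,w(\omega_2)/w(\omega).
\end{equation}

\smallskip\noindent\textit{Lower bound.} If the paths meet, then $\W\ge2$, and \eqref{low} follows from $(b^*_{x_0},b_{x'_0})\le1$. Suppose they are disjoint.

Take a configuration $\omega''$ with a free up-flip at $x_0$, a free down-flip at $x'_0$, and no event of the form $(x_k,x'_l,\tau)$. The procedure along $\gamma$ and the reversed procedure along $\gamma'$ then create and delete different events and change different trajectories. So they commute. Applying both maps $\omega''$ and the fresh times injectively to a configuration with two histories.

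Since $\mathcal U$ is quadratic and each spin changes by at most $2$,
\[
w(\omega_1)w(\omega_2)/w(\omega)\ge e^{-4\beta S}\,w(\omega'').
\]
The fresh times integrate to one. To bound the excluded configurations, single out one forbidden event and regard its flips as free. Their mass is then at most $2\beta SZ$. Hence $\mathsf E\,Y_\gamma\bar Y_{\gamma'}\ge(b^*_{x_0},b_{x'_0})-6\beta S$, which gives \eqref{low} for large $D$.

\smallskip\noindent\textit{Upper bound, step 1: a reference configuration.} Let $I$ be the set of sites $x_k=x'_l$ with $k,l\ge1$. An event of $\omega$ is \textit{shared} if it occurs in both histories. This can happen only in the row of a site of $I$, or for the two final events. The following events are called \textit{special}:
\begin{itemize}
\item $a_1$, $a'_1$ and all shared events;
\item $a_k$ with $x_k\in I$ or $x_{k-1}\in I$, and likewise for $\gamma'$.
\end{itemize}
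The \textit{special data} record which events are shared, the time and second entry of each special event, and the type of each step that precedes a special event. They also record the initial signs for the type I steps of $\gamma'$ in $I$.

Define $\tilde\omega$ as follows. Take the rows of $x_1,\dots,x_n$ from $\omega_1$. Take the rows of those $x'_1,\dots,x'_{n'}$ that are not in $I$ from $\omega_2$. Take all other rows from $\omega$, and omit the two final events.

We claim that away from the times of special events, all flips of $\tilde\omega$ are paired into events. An event in neither history is untouched. A non-special $a_k$ is absent from $\tilde\omega$. If step $k-1$ had type I, its up-flip is absent too. If step $k-1$ had type II, its up-flip is paired with the restored down-flip at $x_{k-1}$. No other undone step removes that up-flip, because undoing a type I step removes only the up-flip of the next event in its own history. The same applies to $\gamma'$, which proves the claim.

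We regard the flips of $\tilde\omega$ at special times as free. They are determined by the special data. Conversely, $\omega$ and both histories are recovered by running the steps forward from three things: $\tilde\omega$, the special data, and the fresh times of the non-special events. Every event time of $\omega$ occurs exactly once among these variables, so the change of variables has Jacobian one.

\smallskip\noindent\textit{Step 2: the weights.} Let $s$, $s+\delta$ and $s+\delta'$ be the trajectories of $\omega$, $\omega_1$ and $\omega_2$. Those of $\tilde\omega$ are $\tilde s=s+\delta+\delta'-1_I\delta'$. At each time,
\begin{align*}
\mathcal U(s+\delta)+\mathcal U(s+\delta')-\mathcal U(s)&=\mathcal U(\tilde s+1_I\delta')-\sum_{x,y}J_{xy}\delta_x\delta'_y\\
&\le\mathcal U(\tilde s)+2\sum_{x\in I}|\phi_x(\tilde s)|+8S .
\end{align*}

Now consider the rates in \eqref{triple}. An event in neither history keeps its rate. The rate of an event in exactly one history cancels. A shared event contributes the inverse of its rate. In addition, a type II step contributes the rate of the event it deleted, while a type I step or a start contributes $\beta^{-1}$.

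Attach each of these last factors to the event added next. For a non-special event, the factor is either the rate of an event of $\tilde\omega$ or the density of a fresh time. The types of the steps concerned are determined by $\tilde\omega$.

Fix the special data and drop all remaining constraints. The fresh times integrate to at most one. By \eqref{ZI} and \eqref{hyp}, the integral over $\tilde\omega$ is at most $e^{8\beta S}e^{\epsilon|I|}Z$.

If $I=\emptyset$ and nothing is shared, the only free flips are the up-flips at $x_0$ and $x'_0$. These terms contribute at most $e^{8\beta S}(b^*_{x_0},b^*_{x'_0})$ to \eqref{up}. For large $D$ this is at most $(b^*_{x_0},b^*_{x'_0})+\W-1$.

\smallskip\noindent\textit{Step 3: the special data.} Sum over the type of the preceding step. A special event $a_k$ with second entry $y$ then carries at most $q_{k-1}(y)$, and $a'_l$ carries at most $q'_{l-1}(y)$, where
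\[
q_k(y):=\beta^{-1}\delta_{yx_k}+\kappa_{x_ky},\qquad q'_l(y):=2\beta^{-1}\delta_{yx'_l}+\kappa_{x'_ly}.
\]
The factor $2$ counts the initial sign that $\tilde\omega$ does not record. Integrate over the time and sum over $y$. An unshared special event contributes at most $C$, and an unshared $a_1$ or $a'_1$ contributes exactly $1$.

Steps have length at most $CR$, so $\kappa_{x_{k-1}y}\le C\kappa_{x_ky}$ and $\kappa_{x'_{l-1}y}\le C\kappa_{x'_ly}$ for all $y$. A shared event at $x_k=x'_l$ therefore contributes at most
\begin{equation}\label{rung}
\beta\sum_y\frac{q_{k-1}(y)\,q'_{l-1}(y)}{\kappa_{x_ky}}\le\frac{\delta_{x_{k-1}x'_{l-1}}}{\beta J_{x_{k-1}x_k}}+C .
\end{equation}
A shared final event contributes at most $\beta\sum_yq_n(y)q'_{n'}(y)/\kappa_{\dagger y}\le CG$.

Each site of $I$ either begins a run or is entered by a common step. Sum over whether its two events are shared, and include the factor $e^\epsilon$ from \eqref{hyp}. A site that begins a run contributes at most $C$. A site entered by the common step $(u,v)$ contributes at most
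\[
e^\epsilon\Big(\frac1{\beta J_{uv}}+C\Big)\le\frac{e^{2\epsilon}}{\beta J_{uv}}
\]
for large $R$. The remaining special events follow the last site of a run, and there are at most two per run.

For large $D$, the terms with $I\ne\emptyset$ and unshared final events thus total at most $\W/2\le\W-1$. The terms with a shared final event total at most $C\W G$. This proves \eqref{up}. \eop

\subsection{Proof of Theorem \ref{fluct}}

Fix $0<h_1\le1$ and an integer $N\ge1/h_1$, and take $L$ large in terms of $R$ and $N$. For $h_1\le h\le1$ put
\[
\mathsf K(h):=\sup_{f\ge0,\ f\ne0}\chi(f)/\|f\|_*^2 .
\]
In finite volume this is a continuous function of $h$. Lemma \ref{LY}(c) gives $\mathsf K(1)\le1$.

\smallskip\noindent\textit{Condition \eqref{hyp} implies $\mathsf K(h)\le K_0$, for a constant $K_0\ge1$ depending only on $d,j,\beta$.} Let $Y_x$ be the average of $Y_{(x_0,\dots,x_n)}$ over the random path from $x$ and over $n$ uniform in $\{1,\dots,N\}$. Define $\bar Y_x$ in the same way. In Lemma \ref{second} we may use the weight $\W$ of the full paths.

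Since $hN\ge1$ and $\sum_{k,l}\rho(x_k-x'_l)\le CN$, the average of $G$ over $n$ and $n'$ is at most
\[
1_{\{\gamma\cap\gamma'\ne\emptyset\}}+C\min\Big(1,\sum_{k,l}\rho(x_k-x'_l)\Big)+V^{-1}\le C(1-\W^{-1})+V^{-1}.
\]
Put $Y(f):=\sum_xf_xY_x$, and similarly $\bar Y(f)$. Time reversal, Lemma \ref{second} and \eqref{chi} give
\begin{align*}
0\le\tfrac12\,\mathsf E\big(Y(f)-\bar Y(f)\big)^2&=\mathsf E\,Y(f)^2-\mathsf E\,Y(f)\bar Y(f)\\
&\le-\tfrac12\chi(f)+C\sum_{x,y}f_xf_y\,(\Gamma_{xy}+V^{-1}).
\end{align*}
The sequence $(1+|i|)^{-5/4}$ is summable. So by Lemma \ref{paths} the last sum is at most $C\|f\|_*^2$, as required.

\smallskip\noindent\textit{For large $R$, the bound $\mathsf K(h)\le2K_0$ implies \eqref{hyp}.} Let $I$ be a subset of a path and put $f_y:=\sum_{x\in I}J_{xy}$. Each slab contains at most $C$ sites of the path. Hence $f\le CR^{-d}$, and the sum of $f$ over each slab is at most $C$. Also $\sum_yf_y=|I|$. It follows that $\|f\|_*^2\le CR^{-d}|I|$, and by \eqref{harris},
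\[
\langle\sigma^3(f)^2\rangle\le CK_0R^{-d}|I| .
\]
Let $q=R^{d/2}$. Apply the Golden--Thompson inequality, Jensen's inequality and Lemma \ref{LY}(a), in this order:
\[
\frac{Z_I}Z\le\big\langle e^{2\beta\sum_{x\in I}|\phi_x|}\big\rangle
\le\Big(\sum_{t\in\{\pm1\}^I}\big\langle e^{2q\beta\sum_{x\in I}t_x\phi_x}\big\rangle\Big)^{1/q}
\le\exp\big(CK_0R^{-d/2}|I|\big).
\]
This gives \eqref{hyp} for $R\ge R_0$, where $R_0$ does not depend on $h_1$, $N$ or $L$.

\smallskip
Thus $\mathsf K$ takes no value in $(K_0,2K_0]$. By continuity and $\mathsf K(1)\le K_0$, we conclude that $\mathsf K(h_1)\le K_0$. By \eqref{chi} and Lemma \ref{LY}(b), all three truncated Duhamel functions of $\sigma^a(f)$ are at most $K_0\|f\|_*^2$. Inequality \eqref{harris} converts them into variances. Since $h_1$ was arbitrary, Theorem \ref{fluct} follows, and with it Theorem \ref{main}. \eop

\section{Conclusion}

For $d\ge4$ the limits of zero field and infinite range commute in the quantum Heisenberg ferromagnet \eqref{H}. Order is present at finite range at every temperature below the Weiss temperature. The threshold $\beta=1$ appears twice: in the self-consistency equation of the approximating Hamiltonian, and as the factor $1/\beta$ per common step in \eqref{rung}.

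Three questions are not settled here. The first is dimension three. There the exponent $5/4$ in Lemma \ref{paths} would become $1/2$, which is not summable, and we cannot verify \eqref{hyp}. The second is the range $\beta<1$, where we prove that $m_R(\beta)\to0$ but not that it vanishes at finite $R$. The third is the nearest-neighbour model in high dimension. Our procedure needs $J_{xy}>0$ for all pairs, since a step of type II may leave the loose end anywhere.

\end{document}
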